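\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\title[Global metastability for compressible flows]{Global stability for viscous compressible\\ flows in an interval with application to\\ the metastability of shock layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time dynamics of arbitrarily large solutions to the isentropic Navier--Stokes equations in a bounded interval, with constant viscosity $\varepsilon$ and compressive inflow--outflow data. The boundary data satisfy one explicit inequality, independent of $\varepsilon$ and of the initial datum; for air, it admits all standing shocks up to Mach number $1.5$. We construct an exact Lyapunov functional by minimizing a weighted relative energy over monotone velocity profiles, and deduce that, for every $\varepsilon>0$, every solution converges exponentially to the steady state.

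When the boundary data form a standing shock and $\varepsilon$ is small, we show that every solution develops a single shock layer within a time polynomial in $1/\varepsilon$. From then on, the layer follows an explicit, exponentially slow law of motion, with an error that is small compared with its width, uniformly in time. No spectral hypothesis is made and no nonlinear term is discarded.
\end{abstract}

\maketitle

\section{Introduction}\label{Sect:Intro}

A dissipative equation is called metastable when its solutions quickly organize into coherent structures, which then creep toward equilibrium on a far longer time scale. A full account of the phenomenon has three parts: the structures must be generated from general data, their motion must be identified, and the final state must be reached. The classical examples are scalar. They include the interfaces of the Allen--Cahn equation \cite{CP,FH} and the shock layers of the viscous Burgers equation in a bounded interval \cite{KK}.

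This article concerns the basic physical system to which the Burgers picture is expected to apply, the {\it isentropic Navier--Stokes equations}
\begin{equation}\label{NS}
	\partial_t\rho+\partial_x(\rho u)=0,\qquad
	\partial_t(\rho u)+\partial_x\bigl(\rho u^2+p(\rho)\bigr)=\varepsilon\,\partial_x^2u .
\end{equation}
Here $x\in I=(-\ell,\ell)$ and $p(\rho)=p_0\rho^\gamma$, with $p_0>0$ and $\gamma>1$. The gas enters from the left and leaves from the right:
\begin{equation}\label{BC}
	\rho(-\ell,t)=\rho_->0,\qquad u(-\ell,t)=u_-,\qquad u(\ell,t)=u_+,\qquad u_->u_+>0.
\end{equation}
We set $m:=\rho_-u_-$ and $\rho_+:=m/u_+$. The density at the outflow is not prescribed.

Suppose that the data satisfy the {\sf Rankine--Hugoniot relation}
\begin{equation}\label{RH}
	m\,u_-+p(\rho_-)=m\,u_++p(\rho_+).
\end{equation}
For $\varepsilon=0$, a jump from $(\rho_-,u_-)$ to $(\rho_+,u_+)$ is then a stationary entropy solution, wherever it is placed. For $\varepsilon>0$ there is only one steady state. One therefore expects a layer of width $\varepsilon$ to form somewhere in $I$ and to be driven to its final position by the exponentially small interaction of its tails with the boundary.
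\vskip.15cm

Let us review what is known. For the Burgers equation, Kreiss and Kreiss \cite{KK} found the exponentially small eigenvalue responsible for the slow convergence. The law of motion was derived formally in \cite{RW,LO} and justified by comparison arguments in \cite{dGK}; the half-line is treated in \cite{LY}. Mascia and Strani \cite{MS1} proposed a framework meant to reach systems, based on a manifold of approximate steady states and on the spectrum of the linearized operators. They proved a result for a quasi-linearized model and applied it to scalar conservation laws. This approach, which is local around the manifold, was pursued for the Jin--Xin model and for a class of parabolic systems in \cite{St1,St2}. The scenario described above for \eqref{NS}--\eqref{RH} was put forward in \cite{MS2}, together with a formal equation for the layer whose coefficient involves an undetermined eigenvalue.

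The steady states of \eqref{NS}--\eqref{BC} were studied by Melinand and Zumbrun \cite{MZ1,MZ2}. In \cite{MZ1} they proved uniqueness, and showed that spectral stability implies stability under small perturbations. They established spectral stability for almost constant states and checked it numerically for large ones. Linearized stability for parabolic systems is analyzed in \cite{KKL}. With inflow and outflow, convergence of {\it all} solutions is known for flows whose velocity is a rigid motion \cite{BFN} and for certain radial flows \cite{FGS}. It is not a consequence of the existence of a convex entropy: for full gas dynamics with an artificial equation of state, \cite{BMZ} gives numerical evidence of multiple steady states and of Hopf bifurcation.

On the whole line, large perturbations of shocks have been handled by means of the relative entropy of Dafermos and DiPerna \cite{Da,Di}. Kang and Vasseur \cite{KV} proved a weighted contraction, up to a shift, for weak shocks; for constant viscosity see \cite{ZZ}. Very recently, Mei and Yuan \cite{MY} reached shocks of any strength, for a class of density-dependent viscosities, by minimizing the weighted relative entropy over all monotone comparison profiles. The contraction estimates of \cite{KV,MY} use an effective velocity which contains the gradient of the density. This quantity is not prescribed by \eqref{BC}, and the corresponding entropy flows into the domain at $x=-\ell$ at an uncontrolled rate. On the half-line, the relative entropy method has been applied to small perturbations of weak shocks located far from the boundary; see for instance \cite{KOW}.
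\vskip.15cm

In summary, for scalar equations the global picture rests on the maximum principle. To our knowledge, it has not been obtained for \eqref{NS}, nor for any other system of gas dynamics. We obtain it here under the following condition on the boundary data.
\vskip.15cm

{\bf H.}\qquad $m\,(u_--u_+)^2<p(\rho_+)\bigl(\gamma u_+-(\gamma-1)u_-\bigr)$.
\vskip.15cm

\noindent
Condition {\bf H} does not involve $\varepsilon$, $\ell$ or the initial datum. For standing shocks with $\gamma=7/5$, it allows the density to increase by a factor $1.98$ across the layer (Example \ref{ex:range}). Under {\bf H} we prove three statements.

{\bf i.} For every $\varepsilon>0$, whether or not \eqref{RH} holds, every solution converges exponentially to the steady state (Theorem \ref{thm:global}).

{\bf ii.} If \eqref{RH} holds and $\varepsilon$ is small, every solution with initial energy of order one is a single viscous shock layer for $t\gg\varepsilon^{-1}|\ln\varepsilon|$ (Theorem \ref{thm:gen}).

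{\bf iii.} From a time of order $\varepsilon^{-3}$ onward, the position of the layer is given, up to $o(\varepsilon)$, by an exact solution of
\begin{equation*}
	\frac{d\xi}{dt}=\frac{\mu_-A_-\,e^{-\mu_-(\ell+\xi)/\varepsilon}-\mu_+A_+\,e^{-\mu_+(\ell-\xi)/\varepsilon}}
	{b_+(\rho_+-\rho_-)},
\end{equation*}
where all the constants are explicit (Theorem \ref{thm:slow}).
\vskip.15cm

The main tool is a Lyapunov functional for \eqref{NS}--\eqref{BC}. We take from \cite{MY} the idea of minimizing over monotone profiles, with a reciprocal weight and a logarithmic cost on the slope. For scalar equations in an interval, functionals of a similar form occur as large deviation rate functions \cite{DLS,BDGJL}. Our functional differs from that of \cite{MY} in that it uses the mechanical energy, the Eulerian coordinate and the level sets of a velocity profile. With these choices the boundary conditions produce no error term at all, and the layer may sit anywhere, even against the boundary. The price is that the dissipation is not positive by structure. Its sign is decided by an algebraic inequality (Lemma \ref{lem:alg}), and this is where {\bf H} is used.

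We do not know whether {\bf H} can be removed. We also do not expect the polynomial times in {\bf ii} and {\bf iii} to be optimal; what matters here is that they are negligible on the exponential time scale of the motion.
\vskip.15cm

The paper has three further sections. Section \ref{Sect:Lyap} deals with general compressive data. There we construct the functional, compute its dissipation and prove global convergence. In Section \ref{Sect:Gen} we turn to standing shocks and show that the dissipation controls the distance from the family of viscous profiles, with constants that are polynomial in $1/\varepsilon$. In Section \ref{Sect:Slow} we derive the law of motion from the conservation of mass and momentum. The errors in this law turn out to be bounded by the dissipation, and hence are integrable in time.

\section{A Lyapunov functional for compressive flows}\label{Sect:Lyap}

By a {\it solution} we mean a global strong solution of \eqref{NS}--\eqref{BC}, that is, $\rho>0$ and
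\begin{equation*}
	\rho,u\in C([0,\infty);H^1(I)),\qquad
	\partial_t\rho,\ \partial_tu,\ \partial_x^2u\in L^2_{\rm loc}([0,\infty);L^2(I)).
\end{equation*}
For local well-posedness we refer to \cite{MZ1}, and for global solvability with large data to \cite{Be,Ka}. These results are not used below, since all our estimates are a priori.

Dividing $\rho$, $p$ and $\varepsilon$ by $m$, which does not affect {\bf H}, we assume from now on that $m=1$. A steady state then has the form $(1/U,U)$, where
\begin{equation*}
	\varepsilon\,U'=-F(U),\qquad F(U):=\Pi-g(U),\qquad g(U):=U+p(1/U),
\end{equation*}
and $\Pi$ is a constant. The boundary conditions hold if and only if $F>0$ in $[u_+,u_-]$ and
\begin{equation}\label{length}
	\int_{u_+}^{u_-}\frac{ds}{F(s)}=L:=\frac{2\ell}{\varepsilon}.
\end{equation}
The integral decreases from $+\infty$ to $0$ as $\Pi$ increases from $\max_{[u_+,u_-]}g$ to $+\infty$. Thus \eqref{length} determines $\Pi$, and there is a unique steady state $(1/U^\varepsilon,U^\varepsilon)$. The letter $F$ always refers to this value of $\Pi$.

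Given a state $(\rho,u)$ and a number $U\in[u_+,u_-]$, set
\begin{equation*}
	w:=u-U,\qquad r:=\rho U-1,\qquad \bar p:=p(1/U),\qquad
	h:=\frac{p(\rho)-\bar p-\gamma\bar p\,r}{\gamma-1}.
\end{equation*}
The {\sf relative energy} of $(\rho,u)$ with respect to $(1/U,U)$ is
\begin{equation*}
	\eta=\eta(\rho,u\,|\,U):=\tfrac12\rho w^2+h.
\end{equation*}
It is nonnegative, and $h$ is comparable to $r^2(1+\rho)^{\gamma-2}$.

\begin{theorem}\label{thm:global}
Let hypothesis {\bf H} be satisfied, and let $\varepsilon,\ell>0$ be arbitrary. There exist $C,c>0$, independent of the solution, such that for every solution the quantity $\mathcal E(t):=\int_I\eta(\rho,u\,|\,U^\varepsilon)\,dx$ satisfies
\begin{equation*}
	\mathcal E(t)\leq C\,\mathcal E(0)\,\min\bigl\{1,\;e^{C\mathcal E(0)-ct}\bigr\}\qquad\textrm{for all }t\geq0.
\end{equation*}
\end{theorem}

In all the proofs we replace $(x,t)$ by $((x+\ell)/\varepsilon,\,t/\varepsilon)$. The viscosity becomes $1$ and the interval becomes $(0,L)$. Integrals and norms $|\cdot|_{L^k}$ are taken over $(0,L)$, and subscripts $x,t$ denote derivatives. Unless otherwise stated, the positive constants $C,c$ are independent of $L$, and $f\asymp f'$ means $cf'\leq f\leq Cf'$.

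\subsection*{The relative energy identity}
Note that $g'(U)=1-\gamma\bar p/U$. We introduce
\begin{equation*}
	\begin{gathered}
	Q:=u\,\eta+(p(\rho)-\bar p)\,w,\qquad
	B:=\rho w^2+(\gamma-1)h+g'(U)\,r\,w,\\
	\Lambda:=-\frac{\partial\eta}{\partial U}=\rho w-\frac{\gamma\bar p}{U}\,r .
	\end{gathered}
\end{equation*}
Considering separately $\rho U\leq2$ and $\rho U\geq2$, one obtains the bounds
\begin{equation}\label{elem}
	\begin{gathered}
	|r|+|p(\rho)-\bar p|+\rho|w|+|\Lambda|\leq C(\eta+\sqrt\eta),\qquad |B|\leq C(\eta+w^2),\\
	\eta(\rho,u\,|\,U_2)\leq C\bigl(\eta(\rho,u\,|\,U_1)+|U_1-U_2|^2\bigr),
	\end{gathered}
\end{equation}
for all $\rho\geq0$, $u\in\R$ and $U,U_1,U_2\in[u_+,u_-]$.

Now let $U=U(x)$ be of class $C^2$ and independent of time. The equations give
\begin{align*}
	(\tfrac12\rho w^2)_t+(\tfrac12\rho u w^2)_x&=w\,u_{xx}-w\,p(\rho)_x-\rho u\,w\,U_x,\\
	h_t+(u h)_x&=-(p(\rho)-\bar p)\,w_x-(\gamma-1)h\,U_x-r\,w\,\bar p_x .
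\end{align*}
Since $\rho u=\rho w+1+r$, their sum reads
\begin{equation}\label{relen}
	\eta_t+Q_x=w\,w_{xx}+w\,\varphi_x+q\,B,
	\qquad\textrm{where}\quad q:=-U_x,\quad \varphi:=F(U)-q.
\end{equation}
The function $\varphi$ measures the failure of $U$ to be steady.

\subsection*{A pointwise inequality}
By continuity, {\bf H} remains true if $u_-$ is replaced by a slightly larger number $\sigma$. We fix such a $\sigma>u_-$ and set
\begin{equation*}
	R:=\sigma-U>0,\qquad D:=\sigma-\gamma R=\gamma U-(\gamma-1)\sigma .
\end{equation*}
As $U$ increases in $[u_+,u_-]$, $R$ decreases. The product $\bar pD$ increases, since its derivative is $\gamma(\gamma-1)\bar pR/U$. Therefore
\begin{equation}\label{lambda}
	D>0\qquad\textrm{and}\qquad\lambda:=\frac{R^2}{\bar p\,D}<1\qquad\textrm{for all }U\in[u_+,u_-].
\end{equation}

\begin{lemma}\label{lem:alg}
Set $\zeta:=w/R$, $\Theta:=\zeta-\frac12\zeta^2$ and
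\begin{equation*}
	\Gamma:=Q-R\,B-\tfrac12\,g'(U)\,w^2-\sigma\,\Theta\,(\eta-R\Lambda).
\end{equation*}
There exists $c>0$ such that
\begin{equation*}
	\Gamma\geq c\,\bigl\{(1+w^2)\,\eta+w^2\bigr\}
	\qquad\textrm{for all }\rho\geq0,\ u\in\R,\ U\in[u_+,u_-].
\end{equation*}
\end{lemma}

\begin{proof}
Let $z:=1-\zeta$, $N:=\frac12(1+z^2)$ and $\gamma':=\gamma/(\gamma-1)$. Then
\begin{equation*}
	\Theta=1-N,\qquad u-\sigma\Theta=\sigma N-Rz,\qquad
	\tfrac12w^2-Rw=-R^2\Theta,\qquad U-(\gamma-1)R=D.
\end{equation*}
We write $h=p(\rho)/(\gamma-1)-\gamma'\bar p\,U\rho+\bar p$ and collect in $\Gamma$ the coefficients of $p(\rho)$, $\rho$ and $1$. This gives
\begin{equation}\label{closed}
	\Gamma=(\sigma N-\gamma Rz)\,\frac{p(\rho)}{\gamma-1}
	-(\sigma N-Rz)\bigl(\gamma'\bar pD+R^2\Theta\bigr)\rho+\bar pDN+R^2\Theta .
\end{equation}
\vskip.15cm

{\it 1. $\Gamma>0$ unless $(\rho,u)=(1/U,U)$.}
Set $s:=\rho U$, $y:=z/N\in[-1,1]$ and
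\begin{equation*}
	a_1:=\frac{\sigma-\gamma Ry}{D}\geq1,\qquad a_2:=\frac{\sigma-Ry}{U}\geq1 .
\end{equation*}
By \eqref{closed} and Young's inequality in the variable $s$,
\begin{align*}
	\frac{\Gamma}{\bar pDN}&=\frac{a_1s^\gamma}{\gamma-1}-\gamma'a_2\Bigl(1+\frac{\lambda\Theta}{\gamma'}\Bigr)s
		+1-\lambda+\frac\lambda N\\
	&\geq 1-\lambda+\frac\lambda N-G(y)\Bigl(1+\frac{\lambda\Theta}{\gamma'}\Bigr)_+^{\gamma'},
	\qquad\textrm{where}\quad G(y):=a_2^{\gamma'}a_1^{1-\gamma'}.
\end{align*}
Since $0<\lambda<1$ and $e^{1-N}\leq1/N$, we have
\begin{equation*}
	\Bigl(1+\frac{\lambda\Theta}{\gamma'}\Bigr)_+^{\gamma'}\leq e^{\lambda\Theta}
	\leq1-\lambda+\lambda e^{\Theta}\leq1-\lambda+\frac\lambda N .
\end{equation*}
Moreover $G(1)=1$ and
\begin{equation*}
	\frac{d}{dy}\ln G=\frac{\gamma R^2\,y}{(\sigma-Ry)(\sigma-\gamma Ry)} .
\end{equation*}
Thus $G$ increases in $[0,1]$. The denominator is larger at $-y$ than at $y$ when $y>0$, so $G(-y)<G(y)$ for $0<y\leq1$. It follows that $G<1$ in $[-1,1)$, and hence $\Gamma>0$ if $z\neq1$. If $z=1$, then $w=0$ and $\Gamma=Dh$.
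\vskip.15cm

{\it 2. The estimate holds near $(1/U,U)$.}
From the definition of $\Gamma$,
\begin{equation*}
	\Gamma=\tfrac12\gamma\bar pD\,r^2-R\,r\,w+\Bigl(1+\frac{\gamma\bar p}{2U}\Bigr)w^2+O(|r|^3+|w|^3),
\end{equation*}
and the quadratic form is positive definite by \eqref{lambda}.
\vskip.15cm

{\it 3. The estimate holds at infinity.}
Using $|z|\leq N$ in \eqref{closed}, we find
\begin{equation*}
	\Gamma\geq N\Bigl\{\frac{D\,p(\rho)}{\gamma-1}+R^2UN\rho-C\rho+(\bar pD-R^2)\Bigr\}.
\end{equation*}
If $\rho+N$ is large, the right-hand side is at least $cN(\rho^\gamma+N\rho+1)$, and this is at least $c(1+w^2)(1+\eta)$. The remaining states form a compact set, on which Step 1 applies.
\end{proof}

\subsection*{The functional and its minimizers}
Let $\mathcal A$ be the set of absolutely continuous non-increasing functions $U$ on $[0,L]$ with $U(0)=u_-$ and $U(L)=u_+$. Set
\begin{equation*}
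	a(U):=\frac1{\sigma-U},\qquad \omega(x):=1-\frac xL,\qquad
	\Phi:=q\ln\frac q{F(U)}-q+F(U)\geq0 .
\end{equation*}
Given a solution and a parameter $\nu\in[0,1]$, we define
\begin{equation}\label{defJ}
	J(t):=\inf_{U\in\mathcal A}\int\Bigl\{\bigl(a(U)+\nu\omega\bigr)\,\eta\bigl(\rho(x,t),u(x,t)\,|\,U(x)\bigr)
	+\frac1\sigma\,\Phi\Bigr\}\,dx .
\end{equation}
Theorem \ref{thm:global} only needs $\nu=0$. In Section \ref{Sect:Gen}, the term $\nu\omega$ will provide control of the density far from the layer. To a profile $U$ we associate
\begin{equation*}
	E:=\int\eta\,dx,\qquad \mathcal D:=\int\bigl(\zeta_x^2+q\,\eta\bigr)\,dx,
	\qquad\textrm{where }\zeta=a(U)\,w .
\end{equation*}

\begin{lemma}\label{lem:min}
{\rm (a)} Every $U\in\mathcal A\cap C^1$ satisfies
\begin{equation}\label{Phi}
	\Phi\leq\frac{\varphi^2}{F(U)},\qquad \int\Phi\,dx\leq2L\,|\varphi|_{L^\infty},\qquad
	|\varphi|_{L^1}\leq\int\Phi\,dx+C\Bigl(\int\Phi\,dx\Bigr)^{1/2}.
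\end{equation}
{\rm (b)} The infimum in \eqref{defJ} is attained. Every minimizer is of class $C^2$, has $q>0$, and satisfies
\begin{equation}\label{EL}
	\varphi_x=\sigma\,q\,\bigl\{a^2\eta-(a+\nu\omega)\Lambda\bigr\},\qquad\quad
	|\varphi|_{L^\infty}\leq C\bigl(\mathcal D+\sqrt{\mathcal D}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
(a) From $\ln(q/F)\leq q/F-1$ we get $\Phi\leq\varphi^2/F=\varphi\,(1-q/F)$. By \eqref{length},
\begin{equation}\label{mean}
	\int\frac{q}{F(U)}\,dx=L,\qquad\textrm{that is,}\qquad\int\frac{\varphi}{F(U)}\,dx=0 .
\end{equation}
The first two bounds follow. For the third, use $\Phi\geq(\sqrt F-\sqrt q)^2$, which gives $|\varphi|\leq\Phi+2\sqrt{q\,\Phi}$, and recall that $\int q\,dx=u_--u_+$.

(b) The integral of $q\ln F(U)+q$ is the same for all $U\in\mathcal A$. So, up to a constant, $\sigma$ times the functional equals
\begin{equation*}
	\int q\ln q\,dx+\int W(x,U(x))\,dx,\qquad W:=\sigma(a+\nu\omega)\,\eta+F .
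\end{equation*}
The functions $W$ and $W_U$ are continuous. Along a minimizing sequence, the slopes $q$ are equi-integrable. A subsequence of slopes converges weakly in $L^1$ and the profiles converge uniformly. By convexity of $q\ln q$, the limit is a minimizer.

Let $U$ be a minimizer and set $V(x):=\int_x^LW_U(x',U(x'))\,dx'$. Vary $q$ along the segment toward any other admissible slope $\tilde q$. Convexity and differentiation at the endpoint give
\begin{equation*}
	\int(q\ln q-qV)\,dx\leq\int(\tilde q\ln\tilde q-\tilde qV)\,dx .
\end{equation*}
By Gibbs' inequality, $q$ is a positive multiple of $e^V$. Hence $q\in C^1$ and $q_x=-qW_U$. Since $a'=a^2$ and $\varphi_x=-qF'(U)-q_x$, this is the equation in \eqref{EL}. Finally, $\varphi$ vanishes somewhere by \eqref{mean}, and $\int|\varphi_x|\,dx\leq C\int q(\eta+\sqrt\eta)\,dx$ by \eqref{elem}.
\end{proof}

The next statement is the core of the paper.

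\begin{proposition}\label{prop:lyap}
There exist $c_0,c>0$ with the following property. If
\begin{equation}\label{nu}
	\nu\,\bigl(J(0)+L+1\bigr)\leq c_0,
\end{equation}
then $J$ is locally absolutely continuous and non-increasing. For almost every $t$, and for every minimizer at time $t$,
\begin{equation}\label{lyap}
	\frac{dJ}{dt}\leq-c\Bigl(\mathcal D+\frac\nu L\,E\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
On a bounded time interval, the integral in \eqref{defJ} changes between two times by at most a constant times the $L^1$ distance between the two states. The constant depends on the solution, but not on $U$. So $J$ is locally absolutely continuous.

Fix a time at which $J$ is differentiable, $(\rho,u)$ is differentiable with values in $L^2$, $u\in H^2$ and the equations hold. Let $U$ be a minimizer at this time. As a function of time, the integral in \eqref{defJ} with this {\it frozen} $U$ touches $J$ from above. The two derivatives therefore coincide, and we can use \eqref{relen}. We have $w=0$ at both ends, $Q=0$ at $x=0$ and $Q=u_+\eta\geq0$ at $x=L$.
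\vskip.15cm

{\it 1. The weight $a$.}
Since $a(U)_x=-a^2q$ and $aw=\zeta$,
\begin{equation*}
	\frac{d}{dt}\int a\,\eta\,dx\leq\int\bigl\{\zeta\,w_{xx}+\zeta\,\varphi_x-q\,(a^2Q-aB)\bigr\}\,dx .
\end{equation*}
From $w_x=R\zeta_x+q\zeta$ and $q_x=g'(U)q-\varphi_x$ we get
\begin{equation*}
	\int\zeta\,w_{xx}\,dx=-\int R\,\zeta_x^2\,dx+\frac12\int\bigl(g'(U)\,q-\varphi_x\bigr)\zeta^2\,dx .
\end{equation*}
The terms containing $\varphi_x$ add up to $\Theta\varphi_x$. Substituting \eqref{EL}, we obtain
\begin{equation}\label{main}
	\frac{d}{dt}\int a\,\eta\,dx\leq-\int R\,\zeta_x^2\,dx-\int a^2q\,\Gamma\,dx-\nu\sigma\int\omega\,q\,\Theta\Lambda\,dx .
\end{equation}
For $\nu=0$, Lemma \ref{lem:alg} concludes the proof.
\vskip.15cm

{\it 2. The weight $\omega$.}
Since $\int\omega\,w\,w_{xx}\,dx=-\int\omega\,w_x^2\,dx\leq0$,
\begin{equation*}
	\frac{d}{dt}\int\omega\,\eta\,dx\leq-\frac1L\int Q\,dx+\int\omega\,(w\,\varphi_x+qB)\,dx .
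\end{equation*}
By \eqref{elem}, \eqref{EL} and Lemma \ref{lem:alg}, we have $|w\varphi_x|+q|B|+q|\Theta\Lambda|\leq Cq\,\Gamma$. Moreover,
\begin{equation*}
	Q\geq u_+\eta-C|w|(\eta+\sqrt\eta)\geq\tfrac12u_+\eta-Cw^2(\eta+1),
	\qquad |w|_{L^\infty}^2\leq CL\int\zeta_x^2\,dx .
\end{equation*}
We multiply by $\nu$, add \eqref{main}, and use $E\leq CJ$. The result is
\begin{equation*}
	\frac{dJ}{dt}\leq-\bigl(c-C\nu(J+L)\bigr)\int\zeta_x^2\,dx-(c-C\nu)\int q\,\Gamma\,dx-\frac{\nu\,u_+}{2L}\,E .
\end{equation*}
If $c_0$ is small, this gives \eqref{lyap} as long as $\nu(J+L+1)\leq2c_0$. By \eqref{nu} and continuity, that condition never fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Take $\nu=0$. In this proof the constants may depend on $L$. Let $F_0>0$ be the minimum of $F$ in $[u_+,u_-]$. By \eqref{EL}, there is $d_0>0$ such that $\mathcal D\leq d_0$ implies $|\varphi|_{L^\infty}\leq\min\{C\sqrt{\mathcal D},F_0/2\}$. In that case $q\geq F_0/2$, so $E\leq C\mathcal D$; also $\int\Phi\,dx\leq C\mathcal D$ by \eqref{Phi}. Hence either $\mathcal D>d_0$ or $J\leq C\mathcal D$, and \eqref{lyap} gives
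\begin{equation*}
	\frac{dJ}{dt}\leq-c\,\min\{J,1\}.
\end{equation*}
While $J>0$, it follows that $(J+\ln J)'\leq-c$. Thus $J(t)\leq J(0)\min\{1,e^{J(0)-ct}\}$.

It remains to compare $J$ with $\mathcal E$. Choosing $U=U^\varepsilon$ in \eqref{defJ}, we get $J\leq C\mathcal E$. Conversely, a minimizer solves $U_x=-F(U)+\varphi$ with $U(0)=u_-$. Gronwall's lemma and \eqref{Phi} give $|U-U^\varepsilon|_{L^\infty}\leq C(J+\sqrt J)$. The left-hand side is bounded, so it is at most $C\sqrt J$. Then $\mathcal E\leq CJ$ by \eqref{elem}.
\end{proof}

\section{Application to standing shocks}\label{Sect:Gen}

From now on we assume \eqref{RH}, which reads $g(u_-)=g(u_+)=:\Pi_0$, and we let $\varepsilon$ be small. We first make hypothesis {\bf H} explicit in this case.

\begin{example}\label{ex:range}\rm
Let $k:=\rho_+/\rho_-=u_-/u_+>1$ be the compression ratio. By \eqref{RH}, $m(u_--u_+)=p(\rho_+)(1-k^{-\gamma})$, and {\bf H} becomes
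\begin{equation*}
	(k-1)\,(\gamma-k^{-\gamma})<1 .
\end{equation*}
The left-hand side increases with $k$, and the inequality holds at least for $k\leq1+1/\gamma$. For $\gamma=7/5$ it holds for $k\leq1.98$. The square of the upstream Mach number is $k(k^\gamma-1)/(\gamma(k-1))$, so all Mach numbers in $(1,1.52]$ are covered.
\end{example}

The function $g$ is strictly convex, with minimum at the sonic velocity $u_\ast\in(u_+,u_-)$. The {\sf viscous shock profile} is the solution of
\begin{equation*}
	S'=g(S)-\Pi_0,\qquad S(0)=u_\ast .
\end{equation*}
It decreases from $u_-$ to $u_+$. Set
\begin{equation*}
	\mu_\pm:=|g'(u_\pm)|,\qquad
	A_\pm:=|u_\ast-u_\pm|\,\exp\int_{u_\ast}^{u_\pm}\Bigl(\frac1{s-u_\pm}-\frac{g'(u_\pm)}{g(s)-\Pi_0}\Bigr)ds .
\end{equation*}
Separation of variables gives
\begin{equation}\label{tails}
	|S(\pm y)-u_\pm|=A_\pm e^{-\mu_\pm y}\bigl(1+O(e^{-\mu_\pm y})\bigr)\qquad\textrm{as }y\to+\infty .
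\end{equation}
For $\xi\in I$ we write $S^\varepsilon_\xi(x):=S((x-\xi)/\varepsilon)$, and we define $\mu>0$ by $1/\mu=1/\mu_-+1/\mu_+$.

We consider initial data such that
\begin{equation}\label{data}
	\int_I\bigl(\rho_0u_0^2+\rho_0^\gamma\bigr)\,dx\leq M,
\end{equation}
where $M$ is arbitrary. Nothing else about the data enters the estimates; in particular, the data may depend on $\varepsilon$. The constants $C,c,\varepsilon_0$ below depend only on $p$, the boundary data, $\ell$ and $M$.

\begin{theorem}\label{thm:gen}
Let {\bf H} and \eqref{RH} be satisfied. If $\varepsilon\leq\varepsilon_0$, every solution with \eqref{data} satisfies, for all $t>0$,
\begin{equation*}
	\inf_{\xi\in I}\int_I\eta\bigl(\rho,u\,|\,S^\varepsilon_\xi\bigr)\,dx
	\leq C\Bigl(e^{-c\,\varepsilon t}+\frac1t+e^{-4\mu\ell/\varepsilon}\Bigr).
\end{equation*}
\end{theorem}

Displacing a layer by its own width costs a relative energy of order $\varepsilon$. For $t\gg\varepsilon^{-1}|\ln\varepsilon|$ the right-hand side is $o(\varepsilon)$, so the estimate resolves the internal structure of the layer.

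\subsection*{Distance from the family of profiles}
We return to the rescaled variables and write
\begin{equation*}
	S_\xi:=S(\cdot-\xi),\qquad \mathcal E_\xi:=\int\eta(\rho,u\,|\,S_\xi)\,dx,\qquad
	\Omega(\xi):=e^{-\mu_-\xi}+e^{-\mu_+(L-\xi)} .
\end{equation*}
For $\xi\in[0,L]$, the profile $S_\xi$ misses the boundary values by
\begin{equation*}
	\alpha_-:=u_--S_\xi(0),\qquad\alpha_+:=S_\xi(L)-u_+,\qquad \alpha_-+\alpha_+\asymp\Omega(\xi).
\end{equation*}
Let $\kappa:=\Pi-\Pi_0>0$. By \eqref{length}, $\kappa\leq(u_--u_+)/L$. Linearizing $g$ at $u_\pm$ in the same formula gives $L=\mu^{-1}\ln(1/\kappa)+O(1)$. Therefore
\begin{equation}\label{kappa}
	\kappa\asymp e^{-\mu L}\asymp\min_{\R}\Omega .
\end{equation}

Choosing $U=U^\varepsilon$ in \eqref{defJ} and using \eqref{data}, we see that $J(0)\leq CL$ for all $\nu\in[0,1]$. We can thus fix $\nu=c/L$ so that \eqref{nu} holds. Proposition \ref{prop:lyap} then reads
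\begin{equation}\label{K}
	\frac{dJ}{dt}\leq-\frac c{L^2}\,\mathcal K,\qquad\textrm{where}\quad\mathcal K:=L^2\,\mathcal D+E .
\end{equation}
At each time we pick a minimizer $U$ and denote by $\hat\xi\in(0,L)$ the point where $U(\hat\xi)=u_\ast$. No regularity of $\hat\xi$ in time will be needed.

\begin{lemma}\label{lem:dist}
At every time,
\begin{align}
	\mathcal E_{\hat\xi}+\Omega(\hat\xi)^2&\leq C\,(J+L\kappa^2),\label{dJ}\\
	\mathcal E_{\hat\xi}+|u-S_{\hat\xi}|_{L^2}^2+L\,\Omega(\hat\xi)^2&\leq C\,(\mathcal K+L\kappa^2),\label{dK}\\
	J&\leq C\,(\mathcal K+\sqrt{\mathcal K}),\label{JK}\\
	J&\leq C\,\bigl(\mathcal E_\xi+L\,\Omega(\xi)\bigr)\qquad\textrm{for all }\xi\in[0,L].\label{trial}
\end{align}
\end{lemma}

\begin{proof}
The difference $v:=U-S_{\hat\xi}$ solves
\begin{equation*}
	v_x=\beta\,v+\varphi-\kappa,\qquad v(\hat\xi)=0,
\end{equation*}
where $\beta$ is the difference quotient of $g$ between $U$ and $S_{\hat\xi}$. For $x>\hat\xi$ we have $U\leq u_\ast$. By convexity, $\beta$ is then at most the difference quotient between $u_\ast$ and $S_{\hat\xi}$. Thus $\beta\leq0$ for $x>\hat\xi$, and $\beta\leq-c$ for $x\geq\hat\xi+1$. The opposite inequalities hold on the left. Hence
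\begin{equation}\label{kernel}
	|v(x)|\leq C\int e^{-c|x-y|}\,|\varphi(y)|\,dy+C\kappa .
\end{equation}
Recall also that $v$ is bounded, that $\Omega(\hat\xi)\leq C(|v(0)|+|v(L)|)$, and that $\mathcal E_{\hat\xi}\leq C(E+|v|_{L^2}^2)$.

If $J\leq1$, then \eqref{Phi} and \eqref{kernel} give $|v|_{L^2}^2+|v|_{L^\infty}^2\leq C(J+L\kappa^2)$. If $J\geq1$, they give $|v|_{L^2}^2\leq C|v|_{L^1}\leq CJ$. This proves \eqref{dJ}.

By \eqref{EL}, \eqref{kernel} and the boundedness of $v$, we have $|v|_{L^\infty}^2\leq C(\mathcal D+\kappa^2)$. Together with $|u-U|_{L^2}^2\leq CL^2\mathcal D$, this proves \eqref{dK}.

By \eqref{Phi} and \eqref{EL}, $J\leq CE+CL(\mathcal D+\sqrt{\mathcal D})$, which implies \eqref{JK}.

Finally, $\tilde U:=S_\xi+\alpha_-(1-x/L)-\alpha_+x/L$ belongs to $\mathcal A$. The corresponding function $\varphi$ is
\begin{equation*}
	g(S_\xi)-g(\tilde U)+\kappa-\frac{\alpha_-+\alpha_+}L=O(\Omega(\xi)).
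\end{equation*}
Using $\tilde U$ in \eqref{defJ}, with \eqref{elem} and \eqref{Phi}, we get \eqref{trial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
By \eqref{JK}, $\mathcal K\geq c\min\{J,J^2\}$. So \eqref{K} gives
\begin{equation*}
	\frac{dJ}{dt}\leq-\frac c{L^2}\,\min\{J,J^2\},\qquad J(0)\leq CL .
\end{equation*}
Thus $J$ decays exponentially until it reaches the value $1$, and after that $1/J$ grows at least linearly. In all cases,
\begin{equation}\label{decay}
	J(t)\leq C\Bigl(L\,e^{-ct/L^2}+\frac{L^2}t\Bigr).
\end{equation}
We insert this in \eqref{dJ} and use \eqref{kappa}. Returning to the original variables multiplies both the energy and the time by $\varepsilon$, and the statement follows.
\end{proof}

\section{Slow motion of the shock layer}\label{Sect:Slow}

It remains to identify the position of the layer. In the original variables, set
\begin{equation*}
	b_\pm:=u_\pm+\frac{p'(\rho_\pm)}{u_\pm},\qquad
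	\Omega^\varepsilon(\xi):=e^{-\mu_-(\ell+\xi)/\varepsilon}+e^{-\mu_+(\ell-\xi)/\varepsilon},
\end{equation*}
and consider the {\sf reduced equation}
\begin{equation}\label{red}
	\frac{d\xi}{dt}=\theta^\varepsilon(\xi):=
	\frac{\mu_-A_-\,e^{-\mu_-(\ell+\xi)/\varepsilon}-\mu_+A_+\,e^{-\mu_+(\ell-\xi)/\varepsilon}}{b_+(\rho_+-\rho_-)} .
\end{equation}
The function $\theta^\varepsilon$ is decreasing. Its only zero attracts every solution of \eqref{red} and lies at $\ell(\mu_+-\mu_-)/(\mu_++\mu_-)+O(\varepsilon)$.

\begin{theorem}\label{thm:slow}
Let {\bf H} and \eqref{RH} be satisfied, let $\varepsilon\leq\varepsilon_0$, and set $T^\varepsilon:=48\,\ell^4\varepsilon^{-3}$. For every solution with \eqref{data} there exists $\xi_0\in I$, with $\Omega^\varepsilon(\xi_0)\leq C\varepsilon^4$, such that the solution of \eqref{red} with $\xi(T^\varepsilon)=\xi_0$ satisfies
\begin{equation}\label{slow}
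	\sup_{t\geq T^\varepsilon}\ \int_I\eta\bigl(\rho,u\,|\,S^\varepsilon_{\xi(t)}\bigr)\,dx
	\leq\frac C\varepsilon\,\Omega^\varepsilon(\xi_0).
\end{equation}
\end{theorem}

The right-hand side of \eqref{slow} is always $O(\varepsilon^3)$. It is exponentially small if $\xi_0$ stays in a compact subset of $I$. The estimate covers the whole migration of the layer, so no error builds up over exponentially long times.

\subsection*{A slowly varying moment}
In the rescaled variables, \eqref{red} becomes $Z'=\theta(Z)$, where
\begin{equation*}
	\theta(Z):=\frac{\mu_-A_-\,e^{-\mu_-Z}-\mu_+A_+\,e^{-\mu_+(L-Z)}}{b_+(\rho_+-\rho_-)},
	\qquad -\theta'\asymp\Omega .
\end{equation*}
As in the projection method \cite{RW,MS1,MS2}, we test the equations against an approximate null function of the adjoint problem. Ours is explicit and does not depend on the position of the layer. Let $e_-(x):=e^{-\mu_-x}$, $e_+(x):=e^{-\mu_+(L-x)}$ and
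\begin{equation*}
	\psi:=1-k_-e_--k_+e_+,\qquad
	\chi:=b_-k_-\bigl(e_--e_-(L)\bigr)+b_+k_+(e_+-1).
\end{equation*}
The constants $k_\pm$ are fixed by $\psi(0)=\psi(L)=0$. Since $e^{-\mu_\pm L}\leq C\kappa$, we have $k_\pm=1+O(\kappa)$. Let $\bar\xi$ be the minimum point of $\Omega$, and define
\begin{equation*}
	\mathcal M[\rho,u]:=\int(\chi\,\rho+\psi\,\rho u)\,dx,\qquad
	X(t):=\bar\xi+\frac{\mathcal M[\rho,u](t)-\mathcal M[1/S_{\bar\xi},S_{\bar\xi}]}{b_+(\rho_+-\rho_-)} .
\end{equation*}

\begin{lemma}\label{lem:moment}
For every $t$ and every $\xi\in[0,L]$,
\begin{equation}\label{Xxi}
	|X-\xi|\leq C\bigl(L\,\Omega(\xi)+\sqrt{L\,\mathcal E_\xi}+\mathcal E_\xi\bigr).
\end{equation}
For almost every $t$ and every $\xi\in[0,L]$,
\begin{equation}\label{Xdot}
	\Bigl|\frac{dX}{dt}-\theta(\xi)\Bigr|\leq C\bigl(L\,\Omega(\xi)^2+\mathcal E_\xi+|u-S_\xi|_{L^2}^2\bigr).
\end{equation}
\end{lemma}

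\begin{proof}
In this proof $w$, $r$, $\eta$ and $B$ are computed with $U=S_\xi$. By \eqref{tails} and the profile equation,
\begin{equation}\label{overlap}
	e_\pm\,\bigl(|S_\xi-u_\pm|+|S_\xi'|\bigr)\leq C\,\Omega(\xi)\qquad\textrm{in }[0,L].
\end{equation}
Since $\rho u-1=\rho w+r$, the bounds \eqref{elem} give
\begin{equation}\label{L1}
	|\rho-1/S_\xi|_{L^1}+|\rho u-1|_{L^1}\leq C\bigl(\sqrt{L\,\mathcal E_\xi}+\mathcal E_\xi\bigr).
\end{equation}
\vskip.15cm

{\it 1. Proof of \eqref{Xxi}.}
We have $\chi=-b_++O(e_-+e_++\kappa)$. Hence, by \eqref{overlap},
\begin{equation*}
	\frac d{d\xi}\,\mathcal M[1/S_\xi,S_\xi]=-\int\chi\,(1/S_\xi)_x\,dx=b_+(\rho_+-\rho_-)+O(L\,\Omega(\xi)).
\end{equation*}
The integral of $\Omega$ between $\bar\xi$ and $\xi$ is at most $C\Omega(\xi)$. Integrating in $\xi$ and using \eqref{L1}, we obtain \eqref{Xxi}.
\vskip.15cm

{\it 2. Proof of \eqref{Xdot}.}
Let $f:=\rho u^2+p(\rho)-u_x-\Pi_0$. No boundary term appears when we differentiate $\mathcal M$, because $\rho u=1$ at $x=0$, $\chi(L)=0$, and $\psi$ vanishes at both ends. Thus
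\begin{equation*}
	\frac{d\mathcal M}{dt}=k_-\mu_-I_--k_+\mu_+I_+,\qquad
	I_\pm:=\int e_\pm\bigl\{f-b_\pm(\rho u-1)\bigr\}\,dx .
\end{equation*}
Set $b(U):=U+\gamma\,p(1/U)$, so that $b(u_\pm)=b_\pm$. Expanding the momentum flux and using $S_\xi'=g(S_\xi)-\Pi_0$, we obtain the exact identity
\begin{equation*}
	f=b(S_\xi)\,(\rho u-1)+g'(S_\xi)\,w-w_x+B .
\end{equation*}
In $I_\pm$ we replace $b(S_\xi)$ by $b_\pm$ and $g'(S_\xi)$ by $g'(u_\pm)=\mp\mu_\pm$, and we drop $B$. By \eqref{elem}, \eqref{overlap} and \eqref{L1}, the error is at most
\begin{equation*}
	C\,\Omega(\xi)\bigl(|\rho u-1|_{L^1}+|w|_{L^1}\bigr)+C|B|_{L^1}
	\leq C\bigl(L\,\Omega(\xi)^2+\mathcal E_\xi+|w|_{L^2}^2\bigr).
\end{equation*}
What remains is an exact derivative. Since $w(0)=\alpha_-$ and $w(L)=-\alpha_+$,
\begin{equation*}
	\int e_\pm(\mp\mu_\pm w-w_x)\,dx=-\bigl[e_\pm w\bigr]_0^L=\alpha_\pm+O(\kappa\,\Omega(\xi)).
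\end{equation*}
Finally, \eqref{tails} gives $\mu_-\alpha_--\mu_+\alpha_+=b_+(\rho_+-\rho_-)\,\theta(\xi)+O(\Omega(\xi)^2)$.
\end{proof}

By \eqref{dK}, the error in \eqref{Xdot} at $\xi=\hat\xi$ is controlled by the dissipation. This allows us to integrate it over all times.

\begin{proposition}\label{prop:shadow}
Suppose that $J(t_0)\leq C_0L^{-2}$, and let $Z$ solve $Z'=\theta(Z)$ with $Z(t_0)=X(t_0)$. Then, for all $t\geq t_0$,
\begin{equation}\label{shadow}
	|X-\hat\xi|\leq C,\qquad |X-Z|\leq C\bigl(L^2J(t_0)+L\kappa\bigr)\leq C,
\end{equation}
with constants that also depend on $C_0$.
\end{proposition}

\begin{proof}
Since $J$ is non-increasing, the first bound follows from \eqref{dJ} and \eqref{Xxi}. It implies $|\theta(X)-\theta(\hat\xi)|\leq C\,\Omega(\hat\xi)\,|X-\hat\xi|$. Using \eqref{Xxi}, \eqref{Xdot}, \eqref{dK} and \eqref{K}, we find
\begin{equation*}
	\Bigl|\frac{dX}{dt}-\theta(X)\Bigr|\leq C(\mathcal K+L\kappa^2)\leq-CL^2\,\frac{dJ}{dt}+CL\kappa^2 .
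\end{equation*}
By \eqref{kappa}, $\theta'\leq-c\kappa$. Therefore
\begin{equation*}
	\frac d{dt}|X-Z|\leq-c\kappa\,|X-Z|-CL^2\,\frac{dJ}{dt}+CL\kappa^2,
\end{equation*}
and integration gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slow}]
Let $T:=L^4$. The time $T^\varepsilon$ corresponds to $3T$. We set $\xi_0:=X(3T)$ and $\Omega_0:=\Omega(\xi_0)$.
\vskip.15cm

{\it 1. There holds $\Omega_0\leq CL^{-4}$, and $|\hat\xi-\xi_0|\leq C$ for $t\in[2T,3T]$.}
By \eqref{decay}, $J(T)\leq CL^{-2}$, so Proposition \ref{prop:shadow} applies with $t_0=T$. The corresponding function $Z$ moves monotonically toward the zero $z_0$ of $\theta$. At $z_0$, both terms of $\Omega$ are comparable to $\kappa$. As long as $Z\leq z_0-1$, we have $\theta(Z)\geq ce^{-\mu_-Z}$, that is, $(e^{\mu_-Z})'\geq c$. The case $Z\geq z_0+1$ is symmetric. Hence
\begin{equation*}
	\Omega(Z(t))\leq C\Bigl(\frac1{t-T}+\kappa\Bigr).
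\end{equation*}
On $[2T,3T]$ we thus have $|Z'|\leq C\Omega(Z)\leq C/T$, and $Z$ moves by a bounded amount. The claim follows from \eqref{shadow}. In particular $\xi_0\in(0,L)$, since $\Omega\geq1$ outside this interval.
\vskip.15cm

{\it 2. There holds $J(3T)\leq CL\,\Omega_0$.}
By \eqref{trial}, \eqref{dK} and Step 1, $J\leq C(\mathcal K+L\Omega_0)$ on $[2T,3T]$. So \eqref{K} gives
\begin{equation*}
	\frac{dJ}{dt}\leq-\frac c{L^2}\,\bigl(J-CL\,\Omega_0\bigr)
\end{equation*}
on this interval. Hence $J(3T)\leq C(e^{-cL^2}+L\Omega_0)$, and $e^{-cL^2}\leq\Omega_0$ for large $L$ by \eqref{kappa}.
\vskip.15cm

{\it 3. Conclusion.}
We apply Proposition \ref{prop:shadow} again, now with $t_0=3T$, so that $Z(3T)=\xi_0$. For $t\geq3T$, $Z$ lies between $\xi_0$ and $z_0$. Therefore $\Omega(\hat\xi)\leq C\Omega(Z)\leq C\Omega_0$. By Step 2, \eqref{dJ}, \eqref{Xxi} and \eqref{shadow},
\begin{equation*}
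	\mathcal E_{\hat\xi}\leq CL\,\Omega_0,\qquad |\hat\xi-X|^2\leq CL^2\Omega_0,\qquad
	|X-Z|^2\leq CL^6\Omega_0^2\leq CL^2\Omega_0 .
\end{equation*}
Since $S'\in L^2(\R)$, the last bound in \eqref{elem} gives
\begin{equation}\label{last}
	\mathcal E_Z\leq C\bigl(\mathcal E_{\hat\xi}+|\hat\xi-Z|^2\bigr).
\end{equation}
Thus $\mathcal E_Z\leq CL^2\Omega_0$, which is \eqref{slow} in the original variables.
\end{proof}

If a layer is already present in the initial datum, no waiting time is needed. In particular, the slow motion can start from any interior point.

\begin{corollary}\label{cor:prepared}
Let {\bf H} and \eqref{RH} be satisfied, and let $\varepsilon\leq\varepsilon_0$. Suppose that, for some $\xi_0\in I$,
\begin{equation*}
	\delta:=\int_I\eta\bigl(\rho_0,u_0\,|\,S^\varepsilon_{\xi_0}\bigr)\,dx+\Omega^\varepsilon(\xi_0)\leq\varepsilon^3 .
\end{equation*}
Then the solution of \eqref{red} with $\xi(0)=\xi_0$ satisfies
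\begin{equation*}
	\sup_{t\geq0}\ \int_I\eta\bigl(\rho,u\,|\,S^\varepsilon_{\xi(t)}\bigr)\,dx\leq C\varepsilon^{-2}\delta .
\end{equation*}
\end{corollary}

\begin{proof}
Condition \eqref{data} holds with a fixed $M$. We work in the rescaled variables. By \eqref{trial}, $J(0)\leq CL\delta\leq CL^{-2}$, and by \eqref{Xxi}, $|X(0)-\xi_0|\leq CL\sqrt\delta$. Since $\theta$ is decreasing, the distance between two solutions of $Z'=\theta(Z)$ does not increase. Let $Z$ be the solution issued from $\xi_0$. Proposition \ref{prop:shadow} gives $|X-Z|\leq C(L\sqrt\delta+L^3\delta)$. By \eqref{dJ} and \eqref{Xxi}, $\mathcal E_{\hat\xi}\leq CL\delta$ and $|X-\hat\xi|^2\leq CL^3\delta$. Then \eqref{last} yields $\mathcal E_Z\leq CL^3\delta$, as claimed.
\end{proof}

Together, the three theorems describe the whole evolution. A single layer is generated from any initial datum in polynomial time. It then migrates according to \eqref{red}, and the solution converges to the steady state $(1/U^\varepsilon,U^\varepsilon)$.

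\end{document}
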